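\documentclass[reqno]{amsart}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\ZFC}{{\rm ZFC}}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\UU}{{\mathbb U}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\restr}{{\upharpoonright}}
\newcommand{\concat}{\mathbin{{}^\smallfrown}}
\newcommand{\st}{\mid}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\theoremstyle{definition}
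\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}


\begin{document}

\title{Rowbottom cardinals of least possible Mahlo rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Shelah, an inaccessible J\'onsson cardinal $\kappa$ is $\kappa\cdot\omega$-Mahlo. We show that this bound is optimal: every Ramsey cardinal $\kappa$ can be forced to become a strongly inaccessible Rowbottom cardinal that is not $(\kappa\cdot\omega+1)$-Mahlo. By the same method, the least weakly compact cardinal can be Rowbottom. Both situations are equiconsistent with a Ramsey cardinal.
\end{abstract}

\maketitle

\section{Introduction}\label{section_introduction}

Partition properties of a cardinal $\kappa$ tend to produce large cardinals below $\kappa$. Building on work of Baumgartner \cite{Bau75}, Feng \cite{Fen90}, and Sharpe and Welch \cite{SW11}, Cody and Holy \cite{CH} measured this effect on a scale of length $\kappa^+$. For example, if $\kappa$ is Ramsey, or merely subtle, then stationarily many $\alpha<\kappa$ are $\Pi^1_\xi$-indescribable for all $\xi<\alpha^+$. Such arguments depend on homogeneous sets. In this paper, we determine how much Mahloness is left when we only ask for large sets on which few colours occur.

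A cardinal $\kappa>\omega_1$ is \emph{Rowbottom} if for all $\lambda<\kappa$ and $c\colon[\kappa]^{<\omega}\to\lambda$, there is $H\in[\kappa]^\kappa$ such that $c$ takes only countably many values on $[H]^{<\omega}$. It is \emph{J\'onsson} if every $c\colon[\kappa]^{<\omega}\to\kappa$ omits a value on $[H]^{<\omega}$ for some $H\in[\kappa]^\kappa$. Ramsey cardinals are Rowbottom, Rowbottom cardinals are J\'onsson, and the three notions have the same consistency strength by work of Mitchell \cite{Mit79,Mit99}.

Much less is known about the actual size of an inaccessible J\'onsson cardinal $\kappa$. Tryba \cite{Try84} and Woodin showed that all of its stationary subsets reflect, and Rinot \cite{Rin14} showed that $\square(\kappa)$ fails. The best lower bound in the Mahlo hierarchy is due to Shelah \cite{She94,She03}: $\kappa$ has to be $\kappa\cdot\omega$-Mahlo. That hierarchy goes on for $\kappa^+$ steps before it reaches the greatly Mahlo cardinals, which in turn lie below the weakly compact ones. Whether Shelah's bound can be improved has been an open problem since then; see Ahmed's survey \cite{Ahm}, and compare \cite[Question 6.1]{BZ}. Our main result is that it cannot.

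\begin{theorem}\label{theorem_main}
If $\kappa$ is Ramsey, then there is a forcing extension in which $\kappa$ is a strongly inaccessible Rowbottom cardinal that is $\kappa\cdot\omega$-Mahlo, but not $(\kappa\cdot\omega+1)$-Mahlo.
\end{theorem}

One might hope to recover the consequences of Ramseyness by assuming weak compactness in addition. The question whether weakly compact J\'onsson cardinals are Ramsey is, we believe, due to Welch. Our method gives a strong negative answer.

\begin{theorem}\label{theorem_wc}
If $\kappa$ is Ramsey, then there is a forcing extension in which $\kappa$ is Rowbottom and is the least weakly compact cardinal.
\end{theorem}

In both proofs, we start with a countable elementary substructure and end extend it $\kappa$ many times. Each step uses up a condition that is generic over the structure built so far, and the difficulty is to find such conditions at limit steps. We therefore grow a whole tree of mutually generic conditions. At each step, those that will be needed later are placed into the next structure, by making them coordinates of a long product.

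In Section \ref{section_review}, we review the Mahlo hierarchy and generic conditions. In Section \ref{section_indiscernibles}, we extract indiscernibles from the model version of the Ramsey operator. In Section \ref{section_preparation}, we introduce a preparatory forcing, and in Section \ref{section_absorption}, we use it to carry out a single step of the construction. Theorem \ref{theorem_wc}, which is the simpler application, is proved in Section \ref{section_wc}. In Section \ref{section_ladders}, we force a combinatorial structure that both bounds the Mahlo rank of $\kappa$ and tells us how to grow our tree, and in Section \ref{section_main}, we prove Theorem \ref{theorem_main}. In Section \ref{section_questions}, we note that our hypothesis is optimal, and ask some questions.

Throughout, \emph{inaccessible} means strongly inaccessible, and posets have a largest element $1$. For a set $Y$ of ordinals, $\acc(Y)$ is the set of all $\delta$ with $0<\delta<\kappa$ and $\sup(Y\cap\delta)=\delta$. We write $\subseteq^*$ for inclusion modulo a finite set, and $A|\gamma$ for $A\cap V_\gamma$. For background on large cardinals and on iterated forcing, we refer to \cite{Kan03} and \cite{Cum10}.

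\section{Review of Mahloness and of generic conditions}\label{section_review}

\subsection{The Mahlo hierarchy}

The Mahlo hierarchy at $\delta$ is defined using canonical functions. For $\xi<\delta$, the canonical function of $\delta\cdot n+\xi$ is $\alpha\mapsto\alpha\cdot n+\xi$, so the part of the hierarchy that concerns us can be described as follows.

A \emph{rank} is a pair $(n,\xi)$ where $n<\omega$ and $\xi$ is an ordinal. Ranks are ordered lexicographically. For $\eta\in\omega\times\delta$, we say that $\delta$ is \emph{$\eta$-Mahlo} if $\delta$ is inaccessible, and for every $\eta'<\eta$ in $\omega\times\delta$, the $\eta'$-Mahlo cardinals are stationary in $\delta$. Thus, $(n,\xi)$-Mahlo means $(\delta\cdot n+\xi)$-Mahlo. A cardinal $\delta$ is \emph{$\delta\cdot\omega$-Mahlo} if it is $(n,0)$-Mahlo for all $n<\omega$. It is \emph{$(\delta\cdot\omega+1)$-Mahlo} if, in addition, stationarily many $\alpha<\delta$ are $\alpha\cdot\omega$-Mahlo.

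\begin{definition}
Let $\kappa$ be inaccessible and $A\subseteq V_\kappa$. An \emph{end extension chain for $A$} is a continuous increasing sequence $\langle X_\beta\st\beta<\kappa\rangle$ of elementary substructures of $\langle V_\kappa,\in,A\rangle$ of size less than $\kappa$ such that $X_0$ is countable, and for every $\beta$ there is an inaccessible $\gamma_\beta\in X_{\beta+1}$ with $X_{\beta+1}\cap\gamma_\beta=X_\beta\cap\kappa$.
\end{definition}

The second conclusion of the next lemma is an easy instance of Shelah's theorem. We include the argument, because the shift in rank that occurs in it will reappear in Section \ref{section_main}.

\begin{lemma}\label{lemma_chains}
Suppose that $\kappa$ is inaccessible, and that every $A\subseteq V_\kappa$ has an end extension chain. Then $\kappa$ is Rowbottom and $\kappa\cdot\omega$-Mahlo.
\end{lemma}
\begin{proof}
Let $X$ be the union of an end extension chain for $A$. If $A$ codes $\lambda<\kappa$ and $c\colon[\kappa]^{<\omega}\to\lambda$, then $c$ maps $[X\cap\kappa]^{<\omega}$ into the countable set $X\cap\lambda=X_0\cap\lambda$. Hence, $\kappa$ is Rowbottom.

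Let $\delta_\beta=\sup(X_\beta\cap\kappa)$, and let $\phi$ be the increasing enumeration of $X\cap\kappa$. Suppose that $\cf(\alpha)>\omega$ and that $C\in X$ is a club subset of $\gamma_\alpha$. Then $C$ is unbounded in $\delta_\alpha$, and so in $\delta_\beta$ for club many $\beta<\alpha$. For such $\beta$, elementarity implies that $C$ is unbounded in $\gamma_\beta$, and thus $\gamma_\beta\in C$. This shows:
\begin{itemize}
\item[$(*)$] If $S\in X$ is a subset of $\gamma_\alpha$ and $\{\beta<\alpha\st\gamma_\beta\in S\}$ is stationary in $\alpha$, then $S$ is stationary in $\gamma_\alpha$.
\end{itemize}
By elementarity, to verify that $\gamma_\alpha$ is $\eta$-Mahlo for some $\eta\in X$, we only have to consider ranks $\eta'\in X$. So by $(*)$ and induction on $\xi$, if $\cf(\alpha)>\omega_\xi$, then $\gamma_\alpha$ is $(0,\phi(\xi))$-Mahlo. By this, $(*)$ and induction on $\alpha$, if $\alpha=\delta_\alpha$ is $(n,\xi)$-Mahlo, then $\gamma_\alpha$ is $(n+1,\phi(\xi))$-Mahlo. If $A$ is a club subset of $\kappa$, then it contains every $\gamma_\alpha$. It follows by induction on $n$ that the $(n,0)$-Mahlo cardinals are stationary in $\kappa$.
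\end{proof}

\subsection{Generic conditions}

Let $M$ be a transitive model of $\ZFC^-$ (with collection and the well-ordering principle), let $X\prec M$, and let $\QQ\in X$ be a poset. A filter on $\QQ$ is \emph{$X$-generic} if it meets $D\cap X$ for every dense $D\in X$. If $G$ is $M$-generic, then $X[G]\prec M[G]$, and $G$ is $X$-generic if and only if $X[G]\cap M=X$. In particular, an $M$-generic filter $G*g$ is $X$-generic if and only if $G$ is $X$-generic and $g$ is $X[G]$-generic.

A \emph{condition} is \emph{$X$-generic} if it extends an element of $D\cap X$ for every dense $D\in X$. An indexed family of conditions $h_a\in\QQ_a$, with each $\QQ_a\in X$, is \emph{mutually $X$-generic} if each of its finite subfamilies is $X$-generic for the corresponding product. This property is preserved when the conditions are strengthened.

Let $\kappa$ be inaccessible. A \emph{full product at $\kappa$} is a poset of the form
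\[\UU=\prod_{(a,i)\in\Lambda\times\kappa}\TT_a,\]
where $\Lambda$ and the posets $\TT_a$ are nonempty subsets of $V_\kappa$, and where conditions are partial functions of size less than $\kappa$. We let $\UU^{(u)}$ be the product, again with supports of size less than $\kappa$, of copies of $\UU$ indexed by $u$. If $0<|u|\le\kappa$, then any bijection between $\kappa$ and $u\times\kappa$ induces an isomorphism between $\UU$ and $\UU^{(u)}$.

\begin{lemma}\label{lemma_splitting}
Suppose that $V_\kappa\in X$, that $\UU\in X$ is a full product at $\kappa$, and that $g\in\UU$ is $X$-generic. Then there are conditions $g_{q,i}\le q$, for $q\in\UU\cap X$ and $i\in X\cap\kappa$, such that any mutually $X$-generic family containing $g$ remains so when $g$ is replaced by all of the $g_{q,i}$.
\end{lemma}
\begin{proof}
Using an isomorphism in $X$, regard $g$ as an element of $\UU^{(\UU\times\kappa\times\kappa)}$. The coordinates of $g$ with indices in $X$ can replace $g$, since projections to finitely many coordinates pull dense sets back to dense sets. Given $q,i\in X$, densely many conditions are below $q$ at some coordinate of the form $(q,i,k)$. Hence, there is $k\in X$ with $g(q,i,k)\le q$, and we let $g_{q,i}=g(q,i,k)$.
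\end{proof}

\section{Indiscernibles from the Ramsey operator}\label{section_indiscernibles}

Assume from now on that $\kappa$ is Ramsey in the ground model $V$. A \emph{weak $\kappa$-model} is a transitive model of $\ZFC^-$ of size $\kappa$ that has $\kappa$ as an element. We use the following characterization, which goes back to Mitchell \cite{Mit79}. It is the instance for the bounded ideal of the equality between the Ramsey operator and its model version; see \cite{SW11} and \cite[Section 7]{CH}.

\begin{theorem}\label{theorem_ramsey}
Every subset of $\kappa$ belongs to a weak $\kappa$-model $M$ for which there is an $M$-normal $M$-ultrafilter $U$ on $\kappa$ such that $\mathcal A\cap U\in M$ whenever $\mathcal A\in M$ has size $\kappa$ in $M$, and such that every countable intersection of elements of $U$ is unbounded in $\kappa$.
\end{theorem}

\begin{lemma}\label{lemma_indiscernibles}
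For every $y\in H(\kappa^+)$, there are a weak $\kappa$-model $M$, a countable $N\prec M$ with $y,V_\kappa\in N$, and an unbounded set $I\subseteq\kappa$ with the following properties.
\begin{enumerate}
\item $I$ is contained in every club subset of $\kappa$ that belongs to $N$.
\item For all $n\ge1$ and $A\subseteq V_\kappa\times[\kappa]^n$ in $N$, there are $A^*\in N$ and a set $B\in N$ of inaccessible cardinals with $I\subseteq B$, such that for all $s\in[B]^n$ and $x\in V_{\min s}$,
\[(x,s)\in A\iff x\in A^*.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Take $M$ and $U$ as in Theorem \ref{theorem_ramsey}, with $y,V_\kappa\in M$. As usual, $U$ contains the clubs of $M$ and the set of inaccessible cardinals. For each $A\in M$ as in (2), there are suitable $A^*\in M$ and $B\in U$. Indeed, the set
\[A'=\{(x,s)\in V_\kappa\times[\kappa]^{n-1}\st\{\gamma\st(x,s\cup\{\gamma\})\in A\}\in U\}\]
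is in $M$. By normality, for $U$-almost all $\gamma$ and all $(x,s)\in V_\gamma$, we have $(x,s\cup\{\gamma\})\in A$ if and only if $(x,s)\in A'$. Now repeat this step $n$ times. Let $N\prec M$ be countable, contain $y$ and $V_\kappa$, and be closed under a choice of $A^*$ and $B$ for each $A$. Let $I=\bigcap(U\cap N)$.
\end{proof}

Fix such $M$, $N$ and $I$. For $J\subseteq I$, possibly in a generic extension of $V$, let
\[N(J)=\{F(s)\st F\in N\textrm{ is a function and }s\in[J]^{<\omega}\cap\dom F\}.\]
Since $M$ can choose witnesses for $\kappa$ many instances of a formula at once, the Tarski--Vaught test shows that $N\cup J\subseteq N(J)\prec M$. Note that $|N(J)|=|J|+\aleph_0$.

\begin{lemma}\label{lemma_hulls}
Suppose that $\gamma\in J'\subseteq I$ and $J=J'\cap\gamma$.
\begin{enumerate}
\item $N(J)\cap V_\kappa\subseteq V_\gamma$, and $\langle V_\gamma,\in,A|\gamma\rangle\prec\langle V_\kappa,\in,A\rangle$ for all $A\subseteq V_\kappa$ in $N(J)$.
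\item Every subset of $V_\gamma$ in $N(J')$ is of the form $A|\gamma$ with $A\subseteq V_\kappa$ in $N(J)$.
\item $N(J')\cap V_\gamma=N(J)\cap V_\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $F\in N$, there is a club in $N$ of ordinals $\gamma$ at which (1) holds for all values $F(s)$ with $s\in[\gamma]^{<\omega}$. This gives (1). For (2), write the given set as $F(s\cup s')$, with $s\subseteq J$ and $\min s'=\gamma$, and apply Lemma \ref{lemma_indiscernibles}(2) to the relation $x\in F(s\cup s')$ between $(x,s)$ and $s'$. For (3), let $x\in N(J')\cap V_\gamma$, and write $\{x\}=A|\gamma$ as in (2). Then $A$ has an element in $N(J)$, and this element is $x$ by (1).
\end{proof}

The next lemma will let us cut a long product into pieces. It is a relative of the higher dimensional $\Delta$-system arguments of Shelah \cite{She88}.

\begin{lemma}\label{lemma_pieces}
Let $\gamma\in I$, and let $H\in V$ be an infinite subset of $I\setminus(\gamma+1)$. There is a family $\mathcal D\subseteq N(\{\gamma\}\cup H)$ in $V$ of exactly $|H|$ many pairwise disjoint nonempty subsets of $\kappa$, each of size at most $\gamma$, such that for any $J\subseteq I\cap\gamma$, every subset of $\kappa$ of size at most $\gamma$ in $N(J\cup\{\gamma\}\cup H)$ is covered by finitely many members of $\mathcal D$.
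\end{lemma}
\begin{proof}
For $s\in[H]^{<\omega}$, let $\mathcal S_s$ be the countable collection of all subsets of $\kappa$ of size at most $\gamma$ in $N(\{\gamma\}\cup s)$. Each set that has to be covered is contained in a member of some $\mathcal S_s$, since we may take a union over all possible parameters from $[\gamma]^{<\omega}$. Call $u\in\mathcal S_s$ \emph{exact for $s$} if $u$ is disjoint from $\bigcup\mathcal S_t$ whenever $s\not\subseteq t$.

We show by induction on $n=|s|$ that every $u\in\mathcal S_s$ is a finite union of sets that are exact for subsets of $s$. Let $s=\{s_0<\dots<s_{n-1}\}$ and $u=\{F(\xi,\gamma,s)\st\xi<\gamma\}$, with $F\in N$. By Lemma \ref{lemma_indiscernibles}(2), there are $B\supseteq I$ in $N$ and sets $E_k\subseteq\gamma$ in $N(\{\gamma\})$, for $k<n$, such that for all $r=\{r_0<\dots<r_n\}\subseteq B\setminus(\gamma+1)$,
\[\xi\in E_k\iff F(\xi,\gamma,r\setminus\{r_k\})=F(\xi,\gamma,r\setminus\{r_{k+1}\}).\]
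If $\xi\in E_k$, then $F(\xi,\gamma,s)$ does not change when $s_k$ is replaced by the least element of $B$ above $s_{k-1}$, or above $\gamma$ if $k=0$. Hence,
\[u_k=\{F(\xi,\gamma,s)\st\xi\in E_k\}\in\mathcal S_{s\setminus\{s_k\}}.\]
It remains to check that $u\setminus\bigcup_{k<n}u_k$ is exact for $s$. Suppose that $F(\xi,\gamma,s)=F'(\xi',\gamma,t)$, where $F'\in N$, $\xi'<\gamma$ and $s_k\notin t$. This equation persists when $s\cup t$ is moved, in an order preserving way, to any other subset of $I\setminus(\gamma+1)$. Choosing two such subsets that differ only at the position of $s_k$, we see that $\xi\in E_k$, as required.

Sets that are exact for different $s$ are disjoint. The sets that are exact for a given $s$ form a countable family that is closed under finite unions and differences. Enumerate it, subtract from each set the earlier ones, and let $\mathcal D$ consist of all nonempty sets obtained in this way. Since $\{\alpha\}$ is exact for $\{\alpha\}$ whenever $\alpha\in H$, we have $|\mathcal D|=|H|$.
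\end{proof}

\section{A preparatory forcing}\label{section_preparation}

Our preparation merges Woodin's fast function forcing with the lottery preparation of Hamkins \cite{Ham00}. We say that a poset is \emph{allowed at $\gamma$} if it is $\alpha$-strategically closed for every $\alpha<\gamma$. Such a poset adds no sequences of ordinals of length less than $\gamma$. Note that strategic closure passes to dense suborders.

\begin{definition}\label{definition_preparation}
We define posets $\PP_\theta$ by recursion on the inaccessible cardinals $\theta\le\kappa$. An \emph{option} at an inaccessible $\gamma<\kappa$ is a pair $(\nu,\dot\QQ)$ such that $\gamma<\nu=|V_\nu|<\kappa$ and $\dot\QQ\in V_\nu$ is a $\PP_\gamma$-name for a poset that is allowed at $\gamma$. Some options at $\gamma$ are declared to be \emph{permitted}, including at least one for which $\nu$ is less than the next inaccessible cardinal.

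A condition in $\PP_\theta$ is a function $p\in V_\theta$, defined on a set of inaccessible cardinals, such that $\dom p$ is bounded below every inaccessible cardinal, and such that for all $\gamma\in\dom p$,
\begin{itemize}
\item $p\restr\gamma\in\PP_\gamma$, and
\item $p(\gamma)=(\nu,\dot\QQ,\dot q)$, where $(\nu,\dot\QQ)$ is a permitted option at $\gamma$ and $\dot q\in V_\nu$ is a $\PP_\gamma$-name for an element of $\dot\QQ$.
\end{itemize}
We let $p'\le p$ if $\dom p'\supseteq\dom p$, and for all $\gamma\in\dom p$, the two conditions use the same option at $\gamma$ and $p'\restr\gamma$ forces the third entry of $p'(\gamma)$ to extend that of $p(\gamma)$. We call $\PP=\PP_\kappa$ a \emph{preparation}.
\end{definition}

Note that $\PP_\gamma=\PP|\gamma$. Fix a permitted option $(\nu,\dot\QQ)$ at $\gamma$, and let $e=e(\gamma,\nu,\dot\QQ)$ be the condition with domain $\{\gamma\}$ and value $(\nu,\dot\QQ,\dot1)$. Conditions below $e$ have no coordinates in $(\gamma,\nu]$. Let $\dot\bS$ be a $\PP$-name for a poset that is allowed at $\kappa$, and let $b\in\PP*\dot\bS$ be below $e$. The \emph{lower part} of $b$ is its restriction to $\gamma+1$, which we view as a condition in $\PP_\gamma*\dot\QQ$. If $r$ extends the lower part of $b$, let $r\concat b$ be the result of replacing that lower part by $r$. Then $r\concat b\le b$, so taking lower parts is a projection.

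We write $b'\le_\gamma b$ if $b'\le b$ and the two conditions have the same lower part. We say that $b$ \emph{reduces} a dense open set $D$ if $\{r\st r\concat b\in D\}$ is dense below the lower part of $b$.

\begin{lemma}\label{lemma_preparation}
In the above situation, the following hold.
\begin{enumerate}
\item $\PP*\dot\bS$ is $(\omega+1)$-strategically closed, and $\le_\gamma$ is $(\nu+1)$-strategically closed.
\item For every $b\le e$ and every family of at most $\nu$ dense open sets, some $b'\le_\gamma b$ reduces all of them.
\item Below $e$, every $\nu$-sequence of ordinals added by $\PP$ is added by $\PP_\gamma*\dot\QQ$.
\item Each inaccessible $\theta\le\kappa$ remains inaccessible after forcing with $\PP_\theta$, and each element of the new $V_\theta$ has a name in the old one.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the second player follows a name for a winning strategy on each coordinate, from the moment at which that coordinate appears. At limit stages, she takes the union of the domains. This is legal, because all coordinates in play are inaccessible cardinals above the length of the game.

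For (2), suppose that $r$ extends the lower part of $b$, and that $c\le r\concat b$ is in $D$. Let $r'$ be the lower part of $c$. Define $b'\le_\gamma b$ by using the domain and the options of $c$ above $\gamma$, together with names that agree with those of $c$ if $r'$ is in the generic filter, and with those of $b$ (or $\dot1$) otherwise. Then $r'\concat b'\le c$. There are at most $\nu$ pairs $(r,D)$ to consider, so by (1) we can deal with all of them in turn.

Item (3) is immediate from (2). These arguments also apply to $\PP_\theta$ if $\nu<\theta$. If $\theta$ is a limit of inaccessible cardinals, then any condition in $\PP_\theta$ can be extended by an arbitrarily large coordinate, so (4) follows from (3). Otherwise, $\PP_\theta$ has size less than $\theta$ below each condition in a dense set.
\end{proof}

\begin{remark}\label{remark_names}
Suppose that $\dot\bS$ is a name for a subset of $V_\kappa$. By (4), the conditions in $(\PP*\dot\bS)\cap V_\kappa$ are dense. They are also $\le_\gamma$-dense below $e$: reduce the set of conditions which identify a given name with one in $V_\kappa$, and then mix at most $\nu$ names. We may and will therefore use only names in $V_\kappa$ when forming such iterations, without affecting Lemma \ref{lemma_preparation}. Similarly, we identify a name $\dot A$ for a subset of $V_\kappa$ with the set of all $(\dot x,p)\in V_\kappa$ such that $p\Vdash\dot x\in\dot A$.
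\end{remark}

\section{Absorbing generic conditions}\label{section_absorption}

In this section, we provide the step from one model of an end extension chain to the next. As in Kunen's \cite{Kun78}, the preparation will anticipate a forcing at $\kappa$, followed by a further forcing that supplies a master condition for it.

Fix a preparation $\PP$ and a $\PP$-name $\dot\RR$ for a poset contained in $V_\kappa$, and let $\BB=\PP*\dot\RR$. Fix a $\BB$-name $\dot\UU^+$ for a poset contained in $V_\kappa$, and let $\BB^+=\BB*\dot\UU^+$. We assume that $\dot\RR$ and $\dot\RR*\dot\UU^+$ are forced to be allowed at $\kappa$. By Remark \ref{remark_names}, we regard $\BB$ and $\BB^+$ as subsets of $V_\kappa$. Let $G^*$ be $\BB$-generic, and let $W=V[G^*]$.

We will use $M$, $N$ and $I$ as in Lemma \ref{lemma_indiscernibles}, always assuming that $N$ contains the above objects, and also a transitive elementary submodel of $H(\kappa^+)$ which contains them and $V_\kappa$. Then $M$ contains the strategies from Lemma \ref{lemma_preparation} for $\BB^+$. Since $V_\kappa\in M$, it is correct about which strategies are winning.

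\begin{definition}
A bounded set $J\subseteq I$ in $W$ is \emph{good} if $G^*$ is $N(J)$-generic. It is \emph{very good} if, in addition, $\UU^+$ contains an $N(J)[G^*]$-generic condition.
\end{definition}

An increasing union of fewer than $\kappa$ good sets is good.

\begin{observation}\label{observation_start}
For every $y\in H(\kappa^+)^V$, we can choose $M$, $N$ and $I$ such that $y\in N$ and $\emptyset$ is very good.
\end{observation}
\begin{proof}
Given $b\in\BB$, choose $N$ with $b,y\in N$. Since $N$ is countable and $\BB^+$ is $(\omega+1)$-strategically closed, there is an $N$-generic condition in $\BB^+$ below $b$. Its restriction to $\BB$ forces $\emptyset$ to be very good. The claim follows by density.
\end{proof}

Suppose that $s\subseteq I$ is finite, and that $\dot\KK,\dot\UU\in N(s)$ are $\BB$-names for a poset contained in $V_\kappa$ and for a full product at $\kappa$ respectively. For $n<\omega$, let $\BB_n=\BB*(\dot\KK\times\dot\UU^n)$. Let $\gamma\in I$ be above $s$. We apply Lemma \ref{lemma_hulls}(1) to these posets and names, and to their forcing relations for first order formulas over $V_\kappa$. This gives
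\[\BB|\gamma=\PP_\gamma*(\dot\RR|\gamma)\quad\textrm{and}\quad\BB_n|\gamma=(\BB|\gamma)*(\dot\KK|\gamma\times(\dot\UU|\gamma)^n),\]
and shows that the restricted names are forced to have the same first order properties over $V_\gamma$ as the original ones have over $V_\kappa$. In particular, $\dot\UU|\gamma$ names a full product at $\gamma$. For $\lambda>\gamma$, let $\dot\QQ_{\gamma,\lambda}$ be the canonical $\PP_\gamma$-name for
\[(\dot\RR|\gamma)*\bigl(\dot\KK|\gamma\times(\dot\UU|\gamma)^{(\lambda)}\bigr),\]
where the product has supports of size less than $\gamma$.

\begin{definition}\label{definition_absorbable}
The pair $(\dot\KK,\dot\UU)$ is \emph{absorbable} if for all $\gamma<\lambda$ in $I$ above $s$,
\begin{enumerate}
\item there is $\nu>\lambda$ such that $(\nu,\dot\QQ_{\gamma,\lambda})$ is a permitted option at $\gamma$, and
\item for each such $\nu$, there is a name $\dot r^*\in V_\kappa$ which is forced by $e(\gamma,\nu,\dot\QQ_{\gamma,\lambda})$ to be a lower bound in $\dot\RR$ of the filter on $\dot\RR|\gamma$ that is added at stage $\gamma$.
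\end{enumerate}
\end{definition}

\begin{theorem}\label{theorem_absorption}
In $W$, suppose that $J$ is good, that $s\subseteq J$ is finite, and that $(\dot\KK,\dot\UU)\in N(s)$ is absorbable. Let $\mu<\kappa$ be an infinite cardinal, and suppose that $k\in\KK$ and $h_a\in\UU$, for $a<\mu$, form a mutually $N(J)[G^*]$-generic family. Then there are a very good set $J'$ and $\gamma\in J'$ such that:
\begin{enumerate}
\item $J'\cap\gamma=J$, $\gamma$ is inaccessible, and $N(J')[G^*]\cap\gamma=N(J)[G^*]\cap\kappa$.
\item $\bar G=G^*|\gamma$ is $\BB|\gamma$-generic over $V$.
\item For each $a<\mu$, there is a $V[\bar G]$-generic filter $\Gamma_a$ on $\UU|\gamma$ such that
\[h_a\in\Gamma_a\in N(J')[G^*].\]
\end{enumerate}
If all options are permitted, then $|J'|$ can be made larger than any given cardinal below $\kappa$.
\end{theorem}
\begin{proof}
We argue by density. Let $b=(p,\dot r)\in\BB$ force the hypotheses for the given $s$ and $\mu$, and for names $\dot J$, $\dot k$ and $\langle\dot h_a\st a<\mu\rangle$ in $V_\kappa$. Working in $V$, choose $\gamma\in I$ such that $b$, $s$ and these names are in $V_\gamma$. Choose $H\subseteq I\setminus(\gamma+1)$ of size $\mu$, and $\lambda\in I$ above $H$. Let $\dot\QQ=\dot\QQ_{\gamma,\lambda}$. If all options are permitted, let $H'$ be a subset of $I\setminus(\lambda+1)$ that is as large as desired and has a largest element $\nu$. Otherwise, let $H'=\emptyset$, and let $\nu$ be least as in Definition \ref{definition_absorbable}(1). In either case, $(\nu,\dot\QQ)$ is a permitted option, and it belongs to
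\[X_0=N(s\cup\{\gamma,\lambda\}\cup H').\]
Let $e=e(\gamma,\nu,\dot\QQ)$, and pick $\dot r^*\in X_0$ as in Definition \ref{definition_absorbable}(2). We will find an extension of $b$ which forces
\[J'=J\cup\{\gamma\}\cup H\cup\{\lambda\}\cup H'\]
to be as required.

\emph{The lower part.} Let $\langle u_a\st a<\mu\rangle$ enumerate, without repetitions, the family $\mathcal D$ given by Lemma \ref{lemma_pieces}. By Lemma \ref{lemma_hulls}(1), each $u_a$ is a subset of $\lambda$. For each $a$, choose a bijection between $\gamma$ and $u_a\times\gamma$ in $N(\{\gamma\}\cup H)$, and let $\pi_a$ denote the isomorphism from $\UU|\gamma$ to $(\UU|\gamma)^{(u_a)}$ that it induces. Since the $u_a$ are disjoint and $\mu<\gamma$,
\[r=\Bigl(p,\ \dot r,\ \Bigl(\dot k,\ \bigcup_{a<\mu}\pi_a(\dot h_a)\Bigr)\Bigr)\]
determines a condition in $\PP_\gamma*\dot\QQ$.

\emph{The upper part.} Enumerate the functions in $N$ as $\langle F_n\st n<\omega\rangle$. Starting from $b_0=(e,\dot r^*,\dot1)$, use Lemma \ref{lemma_preparation} to choose a $\le_\gamma$-decreasing sequence of conditions $b_n\in\BB^+\cap X_0$, such that $b_{n+1}$ reduces every dense open set of the form $F_n(t)$ with $t\in[\nu+1]^{<\omega}$. By interleaving the moves of a winning strategy that belongs to $X_0$, we ensure that there is a $\le_\gamma$-lower bound $b_\omega$.

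The condition $r\concat b_\omega$ forces $\dot r$ into the filter added at stage $\gamma$, and hence forces $\dot r^*\le\dot r$. So its restriction to $\BB$ extends $b$. Assume that this restriction is in $G^*$. Let $X=N(J)$ and $X'=N(J')$, and let $\bar G*g$ be the generic filter induced on
\[\PP_\gamma*\dot\QQ=(\BB|\gamma)*\bigl(\dot\KK|\gamma\times(\dot\UU|\gamma)^{(\lambda)}\bigr).\]
By the choice of $\dot r^*$, we have $\bar G\subseteq G^*$. Since incompatibility is absolute between $\BB|\gamma$ and $\BB$, it follows that $\bar G=G^*|\gamma$. By Lemma \ref{lemma_preparation}, $\gamma$ is inaccessible in $W$, and $W$ has the same $V_\gamma$ as $V[\bar G]$.

\emph{The filter $\bar G*g$ is $X'$-generic.} By Lemma \ref{lemma_hulls}, any dense subset of $\BB|\gamma$ in $X'$ is of the form $D|\gamma$, where $D\in X$ is dense in $\BB$. The filter $G^*$ meets $D\cap X$, which is contained in $V_\gamma$. So $\bar G$ is $X'$-generic. Applying the same argument to $\BB_n$, we see that for distinct $a_1,\dots,a_n<\mu$,
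\begin{equation}\label{equation_generic}
(k,h_{a_1},\dots,h_{a_n})\textrm{ is $X'[\bar G]$-generic for }\KK|\gamma\times(\UU|\gamma)^n.
\end{equation}
Now let $E\in X'[\bar G]$ be a maximal antichain of $\KK|\gamma\times(\UU|\gamma)^{(\lambda)}$. By the $\Delta$-system lemma, $|E|\le\gamma$. Since $|\BB|\gamma|\le\gamma$, there is a set $u\subseteq\lambda$ of size at most $\gamma$ in $X'$ that contains the supports of all members of $E$. By Lemma \ref{lemma_hulls}(3), applied at $\lambda$, we have $u\in N(J\cup\{\gamma\}\cup H)$. So $u\subseteq u_{a_1}\cup\dots\cup u_{a_n}$ for some distinct $a_1,\dots,a_n$. By \eqref{equation_generic}, the condition $(k,\pi_{a_1}(h_{a_1})\cup\dots\cup\pi_{a_n}(h_{a_n}))$ extends an element of $E\cap X'[\bar G]$. This condition is in $g$, and thus $g$ is $X'[\bar G]$-generic.

\emph{The set $J'$ is very good.} Let $D\in X'$ be a dense open subset of $\BB^+$. Since $J'\subseteq\nu+1$, some $b_n$ reduces $D$. As $b_n\in X'$ and $\bar G*g$ is $X'$-generic, there is $r'\in(\bar G*g)\cap X'$ with $r'\concat b_n\in D\cap X'$. The restriction of $r'\concat b_n$ to $\BB$ is in $G^*$, and in $W$, its last component is extended by the last component of $b_\omega$. Hence, $G^*$ is $X'$-generic, and the last component of $b_\omega$ is an $X'[G^*]$-generic condition in $\UU^+$.

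Since $J$ and $J'$ are good, (1) follows from Lemma \ref{lemma_hulls}(3). For (3), let $\Gamma_a$ be the preimage under $\pi_a$ of the restriction of $g$ to $u_a$. It belongs to $X'[G^*]$, because $g$, $u_a$ and $\pi_a$ do.
\end{proof}

\begin{remark}\label{remark_chain}
Suppose that $A\subseteq V_\kappa^W$ has a name in $N$, and that $\langle J_\beta\st\beta<\kappa\rangle$ is a continuous sequence of good sets, with $J_0=\emptyset$, in which each $J_{\beta+1}$ is obtained from $J_\beta$ by Theorem \ref{theorem_absorption}. Then the sets $N(J_\beta)[G^*]\cap V_\kappa^W$ form an end extension chain for $A$.
\end{remark}

\section{The least weakly compact cardinal}\label{section_wc}

For inaccessible $\gamma$, let $\KK_\gamma$ consist of all functions $\sigma\colon\alpha+1\to2$, with $\alpha<\gamma$, that vanish at $0$ and on a club subset of each $\beta\le\alpha$ of uncountable cofinality, ordered by extension. This poset is allowed at $\gamma$, and it adds a nonreflecting stationary subset of $\gamma$ (see \cite[Section 6]{Cum10}). Let $\CC_\gamma$ consist of all pairs $(\sigma,c)$ such that $\sigma\in\KK_\gamma$ and $c\subseteq\sigma^{-1}(0)$ is a closed set containing $0$ and $\max\dom\sigma$. We let $(\sigma',c')\le(\sigma,c)$ if $\sigma'\supseteq\sigma$ and $c'\cap\dom\sigma=c$. Then $\CC_\gamma$ is ${<}\gamma$-directed closed, and $(\sigma,c)\mapsto\sigma$ is a projection to $\KK_\gamma$. Let $\UU_\gamma$ be the full product of $\gamma$ copies of $\CC_\gamma$.

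In this section, we permit those options $(\nu,\dot\QQ)$ at $\gamma$ for which there is $\lambda\in[\gamma,\kappa)$ such that $\dot\QQ$ is forced to be isomorphic to $\KK_\gamma\times\UU_\gamma^{(\lambda)}$, and $\nu$ is least above $\lambda$ with $|V_\nu|=\nu$. Let $\PP$ be the resulting preparation, let $G$ be $\PP$-generic, and let $W=V[G]$.

\begin{lemma}\label{lemma_least_wc}
In $W$, every inaccessible $\theta<\kappa$ has a nonreflecting stationary subset, and $\kappa$ is the least weakly compact cardinal.
\end{lemma}
\begin{proof}
By density, some condition in $G$ either has $\theta$ in its domain, or uses an option $(\nu,\dot\QQ)$ at some $\gamma<\theta$ with $\theta\le\nu$. In the second case, $\theta\le\lambda$ for the corresponding $\lambda$, so $2^\gamma\ge\theta$ in $W$, which is impossible. In the first case, we force with $\KK_\theta\times\UU_\theta^{(\lambda)}$ at stage $\theta$. The second factor does not change $\KK_\theta$, so this adds a nonreflecting stationary set, and no subsets of $\theta$ are added afterwards.

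It remains to show that $\kappa$ has the tree property. Let $\dot T$ be a name for a $\kappa$-tree contained in $V_\kappa$. Since $\kappa$ is weakly compact in $V$, there is an elementary embedding $j\colon M_0\to M_1$ with critical point $\kappa$, between weak $\kappa$-models that are closed under ${<}\kappa$-sequences, such that $\PP,\dot T\in M_0\prec H(\kappa^+)$. Work below a condition in $j(\PP)$ that opts for $\KK_\kappa\times\UU_\kappa^{(\kappa)}$ at $\kappa$. Using Lemma \ref{lemma_preparation} in $M_1$, and the closure of $M_1$, we construct in $V$ a $\le_\kappa$-decreasing sequence of length $\kappa$ such that every dense open set in $M_1$ is reduced by one of its members.

Now force over $W$ with $\CC_\kappa\times\UU_\kappa^{(\kappa)}$. This yields a generic filter $g$ for $\KK_\kappa\times\UU_\kappa^{(\kappa)}$, and $G*g$ together with our sequence generates an $M_1$-generic filter on $j(\PP)$ that contains $j[G]=G$. So $j$ lifts to $M_0[G]$, and $T$ acquires a cofinal branch. Since $\CC_\kappa\times\UU_\kappa^{(\kappa)}$ is ${<}\kappa$-closed, a decreasing sequence of conditions deciding longer and longer parts of this branch yields a cofinal branch in $W$.
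\end{proof}

\begin{lemma}\label{lemma_list}
In $W$, there are functions $a_\beta\colon\beta\to8$, for the limit ordinals $\beta<\kappa$, such that $a_\alpha\restr\beta\ne a_\beta$ whenever $\beta<\alpha$.
\end{lemma}
\begin{proof}
We identify functions from $\beta$ to $8$ with triples of subsets of $\beta$.
\begin{itemize}
\item If $\beta$ is inaccessible, let $a_\beta=(\{0\},\emptyset,S)$, where $S$ is a nonreflecting stationary subset of $\beta$.
\item If $\beta$ is singular, let $a_\beta=(\{1\},\{\cf\beta\},S)$, where $S$ is cofinal in $\beta$ and has order type $\cf\beta$.
\item If $\beta$ is regular and uncountable, but not inaccessible, let $\mu<\beta$ be least with $2^\mu\ge\beta$. Let $a_\beta=(\{2\},\{\mu\},i_\mu(\beta))$, where $i_\mu\colon2^\mu+1\to\mathcal P(\mu)$ is a fixed injection.
\item Let $a_\omega=(\{3\},\emptyset,\emptyset)$.
\end{itemize}
If $\beta<\alpha$ and the first two entries of $a_\alpha\restr\beta$ and of $a_\beta$ agree, then their third entries differ.
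\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_wc}]
By Lemmas \ref{lemma_chains} and \ref{lemma_least_wc}, it suffices to find an end extension chain for a given $A\subseteq V_\kappa$ in $W$. We apply Section \ref{section_absorption} with $\RR$ trivial, $\KK=\KK_\kappa$ and $\UU=\UU^+=\UU_\kappa$. Choose $N$ by Observation \ref{observation_start}, containing names for these posets and for $A$. The pair $(\dot\KK,\dot\UU)$ is absorbable by our choice of permitted options.

Let $T_\beta$ be the set of all $x\colon\beta\to8$ such that $x\restr\alpha\ne a_\alpha$ for all limit ordinals $\alpha\le\beta$. We construct sets $J_\beta$ as in Remark \ref{remark_chain}, writing $X_\beta=N(J_\beta)[G]$, together with conditions $h_x\in\UU\cap X_{\beta+1}$ for $x\in T_\beta$. We require that $\langle h_x\st x\in T_\beta\rangle$ is mutually $X_\beta$-generic, and that $h_x\le h_{x\restr\alpha}$ for $\alpha<\beta$. In particular, the $h_x$ with $x\in T_\beta$ are distinct.

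Suppose that we have reached stage $\beta$. If $\beta$ is not a limit ordinal, then $J_\beta$ is very good, so there is an $X_\beta$-generic $g\in\UU$, which we split using Lemma \ref{lemma_splitting}. For $x\in T_\beta$, let $g_x=g_{q,i}$, where $(q,i)=(h_{x\restr\alpha},x(\alpha))$ if $\beta=\alpha+1$, and $(q,i)=(1,0)$ if $\beta=0$.

If $\beta$ is a limit ordinal and $x\in T_\beta\cup\{a_\beta\}$, then $x\restr\alpha\in T_\alpha$ for all $\alpha<\beta$, and we let $g_x$ be a lower bound of the conditions $h_{x\restr\alpha}$. Finitely many distinct such $x$ have distinct restrictions to all sufficiently large $\alpha<\beta$, and every dense set in $X_\beta$ belongs to $X_\alpha$ for all sufficiently large $\alpha<\beta$. So the $g_x$ are mutually $X_\beta$-generic. In this case, we split $g=g_{a_\beta}$ using Lemma \ref{lemma_splitting}. Note that $a_\beta\notin T_\beta$.

In either case, we have a mutually $X_\beta$-generic family that consists of the $g_x$ for $x\in T_\beta$ and of infinitely many further conditions. Replace one of the latter by its projection $k$ to $\KK$, and apply Theorem \ref{theorem_absorption} to obtain $J_{\beta+1}$. For each $x\in T_\beta$, we get a directed subset of $\UU$ of size less than $\kappa$ which contains $g_x$ and belongs to $X_{\beta+1}$. Let $h_x\in X_{\beta+1}$ be a lower bound of that set.
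\end{proof}

\section{Ladders and graded sets}\label{section_ladders}

To lower the Mahlo rank, our generic conditions will have to skip the stages of high rank. Two of them might then approach a stage of countable cofinality along disjoint sets, leaving us no opportunity to make them mutually generic. We prevent this by making all of them follow a fixed ladder system.

\subsection{Two rank functions}

A \emph{ladder system} assigns to each ordinal $\delta$ of cofinality $\omega$, up to some height, a cofinal set $L_\delta\subseteq\delta$ of order type $\omega$. Fix a ladder system $L$. A set $Y$ is \emph{$L$-closed} if $L_\delta\subseteq^*Y$ for every $\delta\in\acc(Y)$ of cofinality $\omega$.\footnote{We do not ask for $Y$ to be topologically closed. Note that $\sup Y$ may be an element of $\acc(Y)$.} In the following recursive definitions, the least element of the empty set is $\infty$, which is larger than all ranks.

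\begin{definition}\label{definition_graded}
\begin{enumerate}
\item For inaccessible $\delta<\kappa$, let $\rho(\delta)$ be the least $\eta\in\omega\times\delta$ for which there is an unbounded $L$-closed set $Y\subseteq\delta$ such that $\rho(\beta)<\eta$ for all inaccessible $\beta\in\acc(Y)\cap\delta$.
\item Let $Z\subseteq\kappa$ be a set of successor ordinals. We define $t_Z$ on $Z\cup\acc(Z)$. For $z\in Z$, let $t_Z(z)=t_Z(\sup(Z\cap z))$ if $\sup(Z\cap z)\in\acc(Z)$, and let $t_Z(z)=(0,0)$ otherwise. For $\delta\in\acc(Z)$, let $t_Z(\delta)$ be the least $\eta\in\omega\times\delta$ for which there is an $L$-closed set $Y\subseteq Z\cap\delta$, unbounded in $\delta$, such that $t_Z(\beta)<\eta$ for all $\beta\in(Y\cup\acc(Y))\cap\delta$.
\item The set $Z$ is \emph{graded} if $\rho(\delta)<\infty$ for all inaccessible $\delta\in\acc(Z)$, and $t_Z(\delta)<(2,0)$ for all other $\delta\in\acc(Z)$.
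\end{enumerate}
\end{definition}

The values $\rho(\delta)$ and $t_Z(\delta)$ depend only on $Z\cap\delta$ and on the ladders up to $\delta$. They are absolute between models with the same $V_\kappa$.

\begin{lemma}\label{lemma_graded}
\begin{enumerate}
\item If $\rho(\delta)<\eta\in\omega\times\delta$, then $\delta$ is not $\eta$-Mahlo.
\item If $Z$ is graded and $\delta\in\acc(Z)$ is inaccessible, then $\rho(\delta)\le t_Z(\delta)<\infty$.
\item Final segments of graded sets are graded.
\end{enumerate}
\end{lemma}
\begin{proof}
All three items are shown by induction. For (1), if $Y$ witnesses the value of $\rho(\delta)$, then no element of $\acc(Y)\cap\delta$ is $\rho(\delta)$-Mahlo. For (3), we have $t_{Z'}\le t_Z$ whenever $Z'$ is a final segment of $Z$. For the first inequality in (2), a witness for the value of $t_Z(\delta)$ also witnesses that $\rho(\delta)\le t_Z(\delta)$.

For the second inequality, we show that $\rho(\delta)=(n,\xi)$ implies $t_Z(\delta)\le(n+2,\xi)$. Let $Y_0$ witness the value of $\rho(\delta)$, and let
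\[Y=\{z\in Y_0\cap Z\st t_Z(z)<(2,0)\}.\]
If $\beta\in\acc(Y_0)\cap\acc(Z)$ has cofinality $\omega$, then $L_\beta$ is almost contained both in $Y_0$ and in a witness for $t_Z(\beta)<(2,0)$, and so $L_\beta\subseteq^*Y$. Hence, $Y$ is $L$-closed and unbounded in $\delta$. On $\acc(Y)\cap\delta$, the values of $t_Z$ are below $(n+2,\xi)$: at inaccessible points by induction, and elsewhere because $Z$ is graded.
\end{proof}

\subsection{Adding sparse graded sets}

For $f\colon\kappa\to\kappa$, a set $Z$ is \emph{$f$-sparse} if $f(z)<z'$ whenever $z<z'$ are in $Z$. We want a ladder system which admits an unbounded $f$-sparse graded set for every $f$. We will add the ladders first, and then iterate, in the manner of the known forcings for strong club guessing (see \cite{FK05}). In this subsection, we only assume that $\kappa$ is inaccessible.

\begin{definition}\label{definition_iteration}
We define posets $\RR_\xi$ by recursion, given $\RR_\zeta$-names $\dot f_\zeta$ for functions from $\kappa$ to $\kappa$ for $\zeta<\xi$. A condition $p\in\RR_\xi$ consists of
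\begin{itemize}
\item an ordinal $\hgt(p)<\kappa$ and a ladder system $L^p$ on the ordinals up to and including $\hgt(p)$,
\item a set $a^p\subseteq\xi$ of size less than $\kappa$, and
\item for each $\zeta\in a^p$, a set $Z^p_\zeta\subseteq\hgt(p)+1$ that is graded with respect to $L^p$, and that is forced by $p\restr\zeta$ to be $\dot f_\zeta$-sparse.
\end{itemize}
Here, $p\restr\zeta$ is obtained by discarding the coordinates outside of $\zeta$. We let $q\le p$ if $\hgt(q)\ge\hgt(p)$, $L^q$ extends $L^p$, $a^q\supseteq a^p$, and $Z^q_\zeta\cap(\hgt(p)+1)=Z^p_\zeta$ for all $\zeta\in a^p$.
\end{definition}

A coordinate $\zeta\in a^p$ is \emph{ready} if $p\restr\zeta$ forces that $\dot f_\zeta(z)\le\hgt(p)$ for all $z\in Z^p_\zeta$. This is automatic if $Z^p_\zeta$ has no largest element. The \emph{value} $v^p(\zeta)$ is the rank that the next element of $Z=Z^p_\zeta$ would receive: it is $t_Z(\sup Z)$ if $\sup Z\in\acc(Z)$, and $(0,0)$ otherwise. A condition $p$ is \emph{ready} if all of its coordinates are. In this case, let $p^+\le p$ be the condition of height $\hgt(p)+1$ obtained by adding the point $\hgt(p)+1$ to $Z^p_\zeta$ for every $\zeta\in a^p$.

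We can always raise the height of a condition, using arbitrary new ladders. Moreover, if $q\in\RR_\zeta$ extends $p\restr\zeta$, then adding the remaining coordinates of $p$ to $q$ yields a common extension of $p$ and $q$, in which those coordinates keep their values, and stay ready if they were. We refer to this as \emph{extending $p$ below $\zeta$}.

Let $\langle p_i\st i<\alpha\rangle$ be a sequence of ready conditions, of limit length, with $p_{i+1}\le p_i^+$. A \emph{limit} of this sequence is obtained by taking the supremum $\delta$ of the heights, and the unions of the ladder systems, of the sets $a^{p_i}$, and of the sets on each coordinate. If $\cf\alpha=\omega$, we also choose a ladder $L_\delta\subseteq\{\hgt(p_i)+1\st i<\alpha\}$.

\begin{lemma}\label{lemma_limits}
Let $\alpha,\nu<\kappa$, with $\alpha$ a limit ordinal. Suppose that $\langle p_i\st i<\alpha\rangle$ is a decreasing sequence of ready conditions such that $\hgt(p_0)>\nu+\alpha$, $p_{i+1}\le p_i^+$, limits are taken at all limit stages, and $v^{p_{i+1}}(\zeta)<(1,\nu)$ whenever $\zeta\in a^{p_i}$. Then any limit $p_\alpha$ is a ready condition that extends every $p_i$. Furthermore, let $\zeta\in a^{p_\alpha}$ and $n\le1$. If $v^{p_{i+1}}(\zeta)<(n,\nu)$ for all $i$ with $\zeta\in a^{p_i}$, then $v^{p_\alpha}(\zeta)\le(n,\nu+\alpha)$.
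\end{lemma}
\begin{proof}
We argue by induction on $\alpha$. The ordinal $\delta=\hgt(p_\alpha)$ is singular, since $\alpha<\delta$. Fix $\zeta$ and $n$ as in the last statement, noting that $n=1$ always qualifies. Let $Z=Z^{p_\alpha}_\zeta$, and pick $k<\alpha$ with $\zeta\in a^{p_k}$. The set
\[Y=\{\hgt(p_i)+1\st k<i<\alpha\}\subseteq Z\]
is unbounded in $\delta$, and it is $L$-closed by the choice of the ladders. For $k<i<\alpha$, we have $t_Z(\hgt(p_i)+1)=v^{p_i}(\zeta)$. If $i$ is a successor, this is less than $(n,\nu)$. If $i$ is a limit, then it equals $t_Z(\hgt(p_i))$, and is at most $(n,\nu+i)$ by induction. Thus, $Y$ witnesses that $t_Z(\delta)\le(n,\nu+\alpha)$. In particular, $Z$ is graded. By induction on $\zeta$, $p_\alpha\restr\zeta$ is a condition that extends every $p_i\restr\zeta$, and therefore forces $Z$ to be $\dot f_\zeta$-sparse. Since $Z$ has no largest element, $\zeta$ is ready.
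\end{proof}

Values grow when we take limits, so we need to be able to lower them again. The point of the next lemma is that $\nu$ does not depend on the condition that we start with.

\begin{lemma}\label{lemma_reset}
For every $\xi$ and every $a\subseteq\xi$ of size less than $\kappa$, there is $\nu=\nu(\xi,a)<\kappa$ such that the following set is dense in $\RR_\xi$: the set $D(\xi,a)$ of all ready conditions $p$ with $a\subseteq a^p$, such that $v^p(\zeta)<(0,\nu)$ for all $\zeta\in a$, and $v^p(\zeta)<(1,\nu)$ for all $\zeta\in a^p$.
\end{lemma}
\begin{proof}
We proceed by induction on $\xi$, the case $\xi=0$ being trivial. Let $p\in\RR_\xi$. We may assume that $a\subseteq a^p$.

Suppose that $\xi=\zeta+1$, and let $\nu=\nu(\zeta,a\cap\zeta)+1$. We may assume that $\zeta\in a^p$. Make $\zeta$ ready by extending below $\zeta$, deciding the value of $\dot f_\zeta$ at the largest element of $Z^p_\zeta$ if there is one, and raising the height. Add a new point to that coordinate, and make it ready again. Its value is now $(0,0)$. Finally, extend below $\zeta$ into $D(\zeta,a\cap\zeta)$.

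Suppose that $\xi$ is a limit ordinal of cofinality $\mu<\kappa$. Let $\langle\xi_i\st i<\mu\rangle$ be increasing, continuous and cofinal in $\xi$, let $\nu'=\sup_{i<\mu}\nu(\xi_i,a\cap\xi_i)$, and let $\nu=\nu'+\mu+1$. Assume that $\hgt(p)>\nu$. We choose ready conditions $p_i\le p\restr\xi_i$ in $\RR_{\xi_i}$. Let $p_0\in D(\xi_0,a\cap\xi_0)$, let $p_{i+1}\in D(\xi_{i+1},a\cap\xi_{i+1})$ extend both $p_i^+$ and $p\restr\xi_{i+1}$, and take limits at limit stages. By Lemma \ref{lemma_limits}, applied with $\nu'$, this construction goes through, and any limit $p_\mu$ is an extension of $p$ in $D(\xi,a)$.

Suppose finally that $\cf\xi\ge\kappa$. Fix $\xi'<\xi$ with $a\subseteq\xi'$, and let $\nu=\nu(\xi',a)+\omega+1$. Every condition in $\RR_\xi$ belongs to an earlier $\RR_{\xi''}$. So by induction, there are ready conditions $p_n\le p$ of height greater than $\omega$, such that $p_{n+1}\le p_n^+$, and such that $v^{p_{n+1}}(\zeta)<(1,0)$ for all $\zeta\in a^{p_n}$. By Lemma \ref{lemma_limits}, a limit of this sequence is ready, and all of its values are at most $(1,\omega)$. Extend it below $\xi'$ into $D(\xi',a)$.
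\end{proof}

In an extension by $\RR_\xi$, let $L$ be the generic ladder system on $\kappa$. For $\eta\in\omega\times\kappa$, let $\TT_\eta$ consist of all bounded $L$-closed sets $y\subseteq\kappa$ such that $\rho(\beta)<\eta$ for all inaccessible $\beta\in\acc(y)$, ordered by end extension. Initial segments of conditions are conditions, and any sufficiently large ordinal can be added to a condition.

\begin{lemma}\label{lemma_allowed}
For every $\xi$ and every ground model family $\langle\eta_j\st j\in E\rangle$ of elements of $\omega\times\kappa$, the poset $\RR_\xi*\prod_{j\in E}\dot\TT_{\eta_j}$, with supports of size less than $\kappa$ in the product, is allowed at $\kappa$.
\end{lemma}
\begin{proof}
Let $\alpha<\kappa$ and $\nu=\nu(\xi,\emptyset)$, and assume first that $E=\emptyset$. The second player extends each move of her opponent to some $p\in D(\xi,\emptyset)$ of height above $\nu+\alpha$, and plays $p^+$. At a limit stage, she takes a limit $p$ of her earlier choices of $p$, and plays $p^+$. This wins the game of length $\alpha$ by Lemma \ref{lemma_limits}.

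In particular, $\RR_\xi$ adds no ${<}\kappa$-sequences. So in general, densely many conditions are of the form $(p,\vec y)$, where $\vec y$ is a ground model family of subsets of $\hgt(p)+1$. The second player proceeds as before within this dense set, and she also adds $\hgt(p)+1$ to every member of $\vec y$. At a limit stage of height $\delta$, she takes the union on each coordinate of the product. These unions are conditions, because $\delta$ is singular, and because they almost contain $L_\delta$ if $\cf\delta=\omega$.
\end{proof}

\begin{corollary}\label{corollary_sparse}
If $2^\kappa=\kappa^+$, then the names $\dot f_\zeta$ can be chosen such that $\RR_{\kappa^+}$ is $\kappa^+$-cc, adds no ${<}\kappa$-sequences, and forces that for every $f\colon\kappa\to\kappa$, there is an unbounded $f$-sparse graded subset of $\kappa$.
\end{corollary}
\begin{proof}
Conditions with the same height and ladder system that agree on their common coordinates are compatible, so the chain condition follows from the $\Delta$-system lemma. By the usual bookkeeping, we can arrange that every $f$ in the final model is named by some $\dot f_\zeta$. The generic set on coordinate $\zeta$ is $f$-sparse and graded, and it is unbounded since ready conditions are dense.
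\end{proof}

\section{A Rowbottom cardinal of small Mahlo rank}\label{section_main}

We now prove Theorem \ref{theorem_main}. Collapsing $2^\kappa$ to $\kappa^+$ adds no subsets of $\kappa$, so we may assume that $2^\kappa=\kappa^+$ in $V$. Let $\PP$ be the preparation in which all options are permitted, and let $G$ be $\PP$-generic. In $V[G]$, the cardinal $\kappa$ is inaccessible and $2^\kappa=\kappa^+$. Our final model $W_*$ is an extension of $V[G]$ by the poset $\RR_{\kappa^+}$ from Corollary \ref{corollary_sparse}.

In $W_*$, $\kappa$ is inaccessible. If $Z$ is any unbounded graded set, then by Lemma \ref{lemma_graded}(1), no element $\delta$ of the club $\acc(Z)$ is $\delta\cdot\omega$-Mahlo. So $\kappa$ is not $(\kappa\cdot\omega+1)$-Mahlo. By Lemma \ref{lemma_chains}, it remains to find an end extension chain for a given $A\subseteq V_\kappa$ in $W_*$.

\subsection{The setup}

Choose $\xi\in[\kappa,\kappa^+)$ such that $A$ belongs to the intermediate extension $W=V[G^*]$ by $\PP*\dot\RR_\xi$. Note that $W$ and $W_*$ have the same $V_\kappa$ and the same ladder system $L$. Using a bijection in $V$, we index the coordinates of $\RR=\RR_\xi$ by $\kappa$, well-ordered by a relation $\lhd$. In this way, $\RR$ becomes a subset of $V_\kappa$. For $\eta\in\omega\times\kappa$, consider the full product
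\[\UU_\eta=\prod_{\eta\le\eta'\in\omega\times\kappa,\ i<\kappa}\TT_{\eta'}.\]
If $\eta\le\eta'$, then $\UU_{\eta'}$ is a factor of $\UU_\eta$. Let $\UU^+=\UU_{(0,0)}$, and let $\KK$ be the trivial poset. By Lemma \ref{lemma_allowed}, we are in the situation of Section \ref{section_absorption}. Choose $M$, $N$ and $I$ by Observation \ref{observation_start}, such that $N$ contains $\lhd$, and names for $A$, for the sequence of the $\dot f_\zeta$ used in $\RR$, and for the sequence of the $\UU_\eta$.

\begin{lemma}\label{lemma_absorbable}
If $s\subseteq I$ is finite and $\eta\in(\omega\times\kappa)\cap N(s)$, then $(\dot\KK,\dot\UU_\eta)$ is absorbable. Whenever Theorem \ref{theorem_absorption} is applied to this pair, the resulting $\gamma$ satisfies $\rho(\gamma)\le\eta$.
\end{lemma}
\begin{proof}
Let $\gamma<\lambda$ be elements of $I$ above $s$. The clauses of Definition \ref{definition_iteration} are first order over $V_\kappa$. So by elementarity, $\dot\RR|\gamma$ is forced to be a poset as in that definition, with $\gamma$ in place of $\kappa$, and with coordinates ordered by $\lhd|\gamma$. Likewise, $\dot\UU_\eta|\gamma$ is forced to be the corresponding version of $\UU_\eta$. By Lemma \ref{lemma_allowed} at $\gamma$, $\dot\QQ_{\gamma,\lambda}$ is forced to be allowed at $\gamma$, and thus gives rise to permitted options.

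Suppose that we force with it at stage $\gamma$. Then $\gamma$ remains inaccessible. The filter on $\RR|\gamma$ yields a ladder system on $\gamma$, and sets $Z_\zeta\subseteq\gamma$ for $\zeta<\gamma$. The generic set for any one copy of $\TT_\eta|\gamma$ is unbounded in $\gamma$, and witnesses that $\rho(\gamma)\le\eta$ with respect to this ladder system. Hence, each $Z_\zeta$ meets the requirement of gradedness at $\gamma$, as well as below $\gamma$. Let $r^*$ have height $\gamma$, and consist of this ladder system and these sets. By induction along $\lhd$, each restriction $r^*\restr\zeta$ is a condition that extends the corresponding restrictions of all members of the filter, and therefore forces $Z_\zeta$ to be $\dot f_\zeta$-sparse. So $r^*$ is a lower bound of the filter, and its canonical name is in $V_\kappa$.

For the second statement, the copy of $\TT_\eta|\gamma$ with index $0$ in any of the filters $\Gamma_a$ provides a witness in the same way.
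\end{proof}

We define a function $f\colon\kappa\to\kappa$ in $W$. For infinite $z<\kappa$, there are fewer than $\kappa$ many tuples $(J,\eta,\langle h_a\st a<\mu\rangle)$ that satisfy the hypotheses of Theorem \ref{theorem_absorption} for $\UU_\eta$, and for which
\begin{equation}\label{equation_bounds}
J\subseteq z,\quad\eta\in\omega\times z,\quad\mu\le2^{|z|}\quad\textrm{and}\quad h_a\in V_{z+\omega}\textrm{ for all }a<\mu.
\end{equation}
For each of them, fix an outcome of that theorem with $|J'|\ge2^{|z|}$. Let $f(z)<\kappa$ be an upper bound for all of the resulting sets $N(J')\cap\kappa$.

We work in $W_*$ from now on. By Corollary \ref{corollary_sparse} and Lemma \ref{lemma_graded}(3), there is an unbounded $f$-sparse graded set $Z$ with $\min Z>\sup(N\cap\kappa)$. Let $\langle z_\beta\st\beta<\kappa\rangle$ be its increasing enumeration, and let
\[\delta_\beta=\sup\{z_\alpha\st\alpha<\beta\}\quad\textrm{and}\quad\tau_\beta=t_Z(z_\beta).\]
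If $\beta$ is a limit ordinal, then $\tau_\beta=t_Z(\delta_\beta)\in\omega\times\delta_\beta$, by gradedness and Lemma \ref{lemma_graded}(2). Otherwise, $\tau_\beta=(0,0)$.

\subsection{Paths}

The following objects will index our generic conditions. The rank of a path determines the poset to which its condition belongs, the set $D$ lists the stages at which that condition is extended, and $x$ only serves to provide many copies.

\begin{definition}
A \emph{path of rank $\tau$ that ends at $\beta$} is a triple $w=(\tau,D,x)$ such that
\begin{itemize}
\item $D$ is a closed set with maximum $\beta$, and $\{z_\alpha\st\alpha\in D\}$ is $L$-closed,
\item $\tau\in\omega\times\delta_{\min D}$, and $\tau_\alpha<\tau$ for all $\alpha\in D\cap\beta$, and
\item $x\subseteq\sup\{z_\alpha\st\alpha\in D\cap\beta\}$.
\end{itemize}
It is \emph{open} if $\tau_\beta<\tau$, and it is \emph{cofinal} if $\beta\in\acc(D)$. For $\alpha\in D\cap\beta$, let $w\restr\alpha$ be the open path $(\tau,D\cap(\alpha+1),x\cap\sup\{z_{\alpha'}\st\alpha'\in D\cap\alpha\})$.
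\end{definition}

\begin{lemma}\label{lemma_paths}
Let $\beta<\kappa$ be a limit ordinal.
\begin{enumerate}
\item At most $2^{|\delta_\beta|}$ paths end at $\beta$, and $2^{|\delta_\beta|}$ of them are cofinal and of rank $\tau_\beta$.
\item For any finitely many distinct cofinal paths that end at $\beta$, there are unboundedly many $\alpha<\beta$ to which all of them can be restricted, with distinct results.
\end{enumerate}
\end{lemma}
\begin{proof}
The upper bound in (1) is clear. Let $Y$ witness the value of $t_Z(\delta_\beta)$, and let $D$ be the closure of $\{\alpha\st z_\alpha\in Y\}$. The set $\{z_\alpha\st\alpha\in D\}$ contains $Y$ and has the same accumulation points, so it is $L$-closed. If $\alpha\in D\cap\beta$, then $z_\alpha\in Y$ or $\delta_\alpha\in\acc(Y)$, and so $\tau_\alpha<\tau_\beta$. After removing an initial segment of $D$, we have $\tau_\beta\in\omega\times\delta_{\min D}$. Then $(\tau_\beta,D,x)$ is a cofinal path for every $x\subseteq\delta_\beta$.

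For (2), it suffices to show that the sets $D$ of the given paths have unboundedly many common elements below $\beta$. If $\cf\beta>\omega$, this holds because they are club in $\beta$. If $\cf\beta=\omega$, then each of the sets $\{z_\alpha\st\alpha\in D\}$ almost contains $L_{\delta_\beta}$.
\end{proof}

\subsection{The construction}

We construct a sequence $\langle J_\beta\st\beta<\kappa\rangle$ as in Remark \ref{remark_chain}, which will complete the proof of Theorem \ref{theorem_main}. Writing $X_\beta=N(J_\beta)[G^*]$, we require:
\begin{enumerate}
\item[(a)] $X_\beta\cap\kappa\subseteq z_\beta$ and $|J_{\beta+1}|\ge2^{|z_\beta|}$.
\end{enumerate}
It follows that $X_\beta\cap\kappa$ has order type at least $\delta_\beta$. If $\beta$ is a limit ordinal, it also follows that $\delta_\beta$ is a strong limit cardinal, and that $X_\beta\cap\kappa$ is a subset of $\delta_\beta$ of size $\delta_\beta$.

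The sets $X_\beta\cap\kappa$ will be initial segments of one another. Let $\phi$ denote their common increasing enumeration, and for a rank $\tau=(n,\zeta)$, let
\[\hat\tau=(n+1,\phi(\zeta)).\]
The map $\tau\mapsto\hat\tau$ is strictly increasing, and $\tau<\hat\tau$. If $\tau$ is $\tau_\beta$, or is the rank of a path that ends at $\beta$, then $\hat\tau$ is determined by $X_\beta$ and belongs to $X_\beta$.

Along with $J_{\beta+1}$, we choose a condition $h_w\in\UU_{\hat\tau}\cap X_{\beta+1}$ for each open path $w=(\tau,D,x)$ that ends at $\beta$, subject to two further requirements.
\begin{enumerate}
\item[(b)] The conditions $h_w$, for the open paths $w$ that end at $\beta$, are mutually $X_\beta$-generic.
\item[(c)] If $\alpha\in D\cap\beta$, then $h_w\le h_{w\restr\alpha}$, and $z_\beta\in h_w(j)$ for all $j\in\dom h_{w\restr\alpha}$.
\end{enumerate}

We start with $J_0=\emptyset$, and take unions at limit stages. Suppose that $J_\beta$ has been defined, as well as $h_w$ for all open paths that end before $\beta$. Let $\eta=\hat\tau_\beta$. We first find a mutually $X_\beta$-generic family in $\UU_\eta$ which includes a condition $g_w$ for each open path $w$ ending at $\beta$, such that $g_w$ extends all of the conditions $h_{w\restr\alpha}$.

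\medskip

\emph{Step 1: Taking unions along cofinal paths.} Suppose that $\beta$ is a limit ordinal. Let $w=(\tau,D,x)$ be a cofinal path that ends at $\beta$, with $\tau\ge\tau_\beta$, and let $h^*_w$ be the coordinatewise union of the conditions $h_{w\restr\alpha}$ for $\alpha\in D\cap\beta$.

We claim that $h^*_w\in\UU_{\hat\tau}$. Each of its coordinates $y$ is a subset of $\delta_\beta$, and by (c), it contains $z_\alpha$ for all sufficiently large $\alpha\in D\cap\beta$. All proper initial segments of $y$ are conditions, so we only have to consider the accumulation point $\delta_\beta$. If $\cf\delta_\beta=\omega$, then $L_{\delta_\beta}\subseteq^*y$, because $\{z_\alpha\st\alpha\in D\}$ is $L$-closed. If $\delta_\beta$ is inaccessible, then by Lemma \ref{lemma_graded}(2),
\[\rho(\delta_\beta)\le\tau_\beta\le\tau<\hat\tau.\]
This proves the claim.

Every dense set in $X_\beta$ belongs to $X_\alpha$ for all sufficiently large $\alpha<\beta$. So by (b) and Lemma \ref{lemma_paths}(2), the conditions $h^*_w$ are mutually $X_\beta$-generic.

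\medskip

\emph{Step 2: Using up the paths of rank $\tau_\beta$.} Suppose again that $\beta$ is a limit ordinal. The cofinal paths of rank $\tau_\beta$ are not open, and their conditions belong to $\UU_\eta$. By Lemma \ref{lemma_paths}(1), we can injectively assign such a path $w'$ to each open cofinal path $w$, and have one such path $w_0$ left over. If $w$ has rank $\tau$, let $g_w\in\UU_\eta$ agree with $h^*_w$ on the coordinates of $\UU_{\hat\tau}$, and with $h^*_{w'}$ on the remaining coordinates. Let $g=h^*_{w_0}$. We have only discarded and regrouped factors, so $g$ and the $g_w$ are mutually $X_\beta$-generic.

If $\beta$ is not a limit ordinal, then there are no cofinal paths, and $J_\beta$ is very good. In this case, let $g$ be the restriction to $\UU_\eta$ of an $X_\beta$-generic condition in $\UU^+$.

\medskip

\emph{Step 3: The remaining paths.} Replace $g$ by the conditions $g_{q,i}$ from Lemma \ref{lemma_splitting}. We count the paths that end at $\beta$ and are not cofinal. There are none if $\beta=0$, at most $2^{|z_\alpha|}$ if $\beta=\alpha+1$, and at most $\delta_\beta$ if $\beta$ is a limit ordinal. So by (a), we can assign distinct ordinals $i(w)\in X_\beta\cap\kappa$ to them. For such a path $w=(\tau,D,x)$ that is open, let $g_w=g_{q,i(w)}$, where $q=h_{w\restr\max(D\cap\beta)}$ if $D\cap\beta\ne\emptyset$, and $q=1$ otherwise. Note that $q\in\UU_\eta\cap X_\beta$. We keep the unused $g_{q,i}$ in our family, so that it is infinite. Its size is at most $2^{|z_\beta|}$.

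\medskip

\emph{Step 4: Absorption.} Replace each member of the family by the coordinatewise union of all conditions in $X_\beta$ that it extends. This is a condition, since we are passing to initial segments. The family remains mutually $X_\beta$-generic, and $g_w$ still extends each $h_{w\restr\alpha}$. All ordinals that occur in these conditions are now below $z_\beta$, so we can strengthen each of them by adding $z_\beta$ to every coordinate in its domain.

The resulting family, together with $J_\beta$ and $\eta$, belongs to $V_\kappa$ and thus to $W$, and it satisfies \eqref{equation_bounds} for $z=z_\beta$. Let $J_{\beta+1}$, $\gamma$ and the filters $\Gamma_w\ni g_w$ be given by the outcome of Theorem \ref{theorem_absorption} that we fixed when defining $f$. Then $|J_{\beta+1}|\ge2^{|z_\beta|}$, and $X_{\beta+1}\cap\kappa\subseteq z_{\beta+1}$ because $f(z_\beta)<z_{\beta+1}$. So (a) is preserved.

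For an open path $w$ of rank $\tau$ that ends at $\beta$, let $h_w$ be the coordinatewise union of $\Gamma_w$, restricted to the coordinates of $\UU_{\hat\tau}$. Since $\Gamma_w$ and $\hat\tau$ are in $X_{\beta+1}$, so is $h_w$. Each coordinate of $h_w$ is an unbounded subset of the inaccessible cardinal $\gamma$ whose proper initial segments are conditions, and by Lemma \ref{lemma_absorbable},
\[\rho(\gamma)\le\eta=\hat\tau_\beta<\hat\tau.\]
Hence, $h_w\in\UU_{\hat\tau}$. As $h_w$ extends the restriction of $g_w$ to $\UU_{\hat\tau}$, both (b) and (c) hold. This completes the construction, and the proof of Theorem \ref{theorem_main}. \hfill$\Box$

\section{Consistency strength and some questions}\label{section_questions}

Every J\'onsson cardinal is Ramsey in the Dodd--Jensen core model $K$ (see \cite{Mit79,Mit99}), and $K$ is not changed by set forcing. So the hypothesis of our theorems is optimal. Moreover, if we start in $K$ with its least Ramsey cardinal, then no smaller cardinal is J\'onsson in our extensions. This yields the following.

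\begin{corollary}
The following are equiconsistent over $\ZFC$.
\begin{enumerate}
\item There is a Ramsey cardinal.
\item There is a J\'onsson cardinal, and the least such cardinal $\kappa$ is inaccessible, Rowbottom, and not $(\kappa\cdot\omega+1)$-Mahlo.
\item There is a J\'onsson cardinal, and the least such cardinal is Rowbottom and is the least weakly compact cardinal. \hfill$\Box$
\end{enumerate}
\end{corollary}

Theorem \ref{theorem_main} is also sharp with respect to the number of colours. By results of Todor\v{c}evi\'c \cite[Theorem 8.1.11]{Tod07} and of Lambie-Hanson and Rinot \cite[Lemma 2.12]{LHR21}, an inaccessible $\kappa$ that is not greatly Mahlo satisfies $\kappa\nrightarrow[\kappa]^2_\omega$. Our model shows that $\omega$ cannot be replaced by $\omega_1$ in this statement.

Both of our constructions absorb many conditions at a single cardinal $\gamma$, and they make $2^\gamma$ large for this purpose. We do not know whether this can be avoided.

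\begin{question}
Does the ${\rm GCH}$ imply that inaccessible J\'onsson cardinals are greatly Mahlo? Does it imply that weakly compact J\'onsson cardinals are Ramsey?
\end{question}

In Theorem \ref{theorem_main}, we only control the Mahlo ranks on a club subset of $\kappa$, since the preparation leaves long intervals untouched.

\begin{question}
Can the least cardinal $\kappa$ that is $\kappa\cdot\omega$-Mahlo be J\'onsson?
\end{question}

Finally, one may ask whether Theorem \ref{theorem_wc} extends through the hierarchy of higher indescribability that is studied in \cite{CH}.

\begin{question}
Can a Rowbottom cardinal $\kappa$ be $\Pi^1_\xi$-indescribable for all $\xi<\kappa^+$ without being subtle?
\end{question}

\end{document}
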